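# Scattering and Chaos of Monopoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how an arbitrary geodesic on the moduli space of $SU(2)$ Bogomolny monopoles of charge $k$ breaks up at large times. The monopole always separates into dyonic clusters of size $O(t^{2/3})$ with distinct limiting velocities. The centre of each cluster moves uniformly, apart from a logarithmic drift which we calculate. The proof rests on exact local conservation laws for geodesic motion, and needs no formula for the metric.

We also prove that the motion within a cluster can be chaotic. The geodesic flow has positive topological entropy for every $k\ge2$. Two monopoles admit no rotationally invariant analytic integral beyond the known ones. They can capture one another permanently, or recede to unbounded distances while returning infinitely often.

## 1 Introduction

The $SU(2)$ Bogomolny monopoles of charge $k$ form a complete hyperkähler manifold $M_k$ of dimension $4k$ [2]. Manton [17] proposed that slowly moving monopoles follow its geodesics, and Stuart [20] justified the approximation. The geodesic flow on $M_k$ is thus the $k$-body problem for monopoles.

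For $k=2$ the metric is known [2]. Its asymptotic form has a Keplerian geodesic flow [8], and the exact metric has closed and bounded geodesics [3, 24]. Numerical work points to chaotic scattering [22], but to our knowledge this has not been proved. For $k>2$, Hitchin, Manton and Murray [12] obtained scattering processes by imposing a symmetry, and most later examples, such as [4, 14], arise in the same way. The metric has been approximated where all the monopoles are far apart, or form separated clusters of bounded size [9, 5, 16], and a description of all the asymptotic regions has been announced [7]. A general geodesic, however, need not remain in any one such region. Two basic questions therefore remain. What eventually happens to an arbitrary $k$-monopole motion? And is the motion integrable, as the static equations are?

Our first result (Theorem 1) applies to every geodesic, for every $k$. As $t\to\infty$ the monopole resolves into clusters of size $O(t^{2/3})$. Each has a limiting velocity, electric charge and internal energy, and its centre has the form
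$$X_j(t)=v_jt+\gamma_j\log t+X_j^0+O(t^{-1/3}).$$
The formula for $\gamma_j$ extends the force law of Gibbons and Manton [9] to arbitrary clusters. It shows that the internal energy of a cluster attracts all the others.

Our second result (Theorems 2 and 3) shows that the internal motion has no such simple description. The two-monopole flow contains a shift on infinitely many symbols. In particular the exponent $2/3$ is sharp, and a cluster need neither stay bounded nor disperse. Chaotic motion then occurs in every charge $k\ge2$.

The models for these statements come from celestial mechanics. Theorem 1 is the analogue of results of Marchal and Saari [18] and of Dereziński (see [6]) for point particles, and Section 5 uses a one-dimensional version of Graf's convexity method [10]. The ingredient special to monopoles is a conserved stress tensor which decays uniformly over the whole of $M_k$. The symbolic dynamics follows Sitnikov, Alekseev and Moser [1, 19]. It depends on an exponentially small effect, as in the restricted three-body problem [11], and we detect this effect by moving into complex time, as in [13].

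Section 2 recalls the geodesic equation, and Section 3 derives the conservation laws. In Section 4 we assign $k$ approximate positions to any monopole and estimate the fields in terms of them. Sections 5 and 6 prove Theorem 1. In Section 7 we write the two-monopole problem as a perturbed Kepler problem. We calculate the electric charge exchanged in a distant encounter in Section 8, and construct the chaotic motions in Section 9.

All our results concern geodesic motion, and we make no claim about radiation in the full field theory. Sections 7 to 9 are independent of Sections 3 to 6 and have their own notation and units.

## 2 Monopoles and geodesics

Give $\mathfrak{su}(2)$ the inner product $\langle X,Y\rangle=-\frac12\operatorname{tr}XY$. A monopole of charge $k$ consists of a connection $A$ on $\mathbf R^3$, with covariant derivative $D$ and magnetic field $B$, and a Higgs field $\Phi$, such that
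$$B=D\Phi,\qquad |\Phi|\to1\ \text{at infinity},\qquad \int|B|^2=2\pi k.$$
Then $D\cdot B=D^2\Phi=0$ and $|\Phi|\le1$. Let $G=(-\Delta)^{-1}$ be convolution with $1/4\pi|x|$. The energy density $e=|B|^2$ satisfies
$$e=\tfrac12\Delta|\Phi|^2,\qquad 1-|\Phi|^2=2Ge. \tag{1}$$

For a variation $\psi=(\phi,a)$ of $(\Phi,A)$, put
$$\mathcal D\psi=\big(D\cdot a+[\Phi,\phi],\ D\times a-D\phi+[\Phi,a]\big).$$
The adjoint $\mathcal D^*$ is obtained by reversing the sign of $\Phi$. With $L=-D^2-(\operatorname{ad}\Phi)^2$ we have
$$\mathcal D\mathcal D^*=L,\qquad \mathcal D^*\mathcal D=L+\mathcal B, \tag{2}$$
where $\mathcal B\psi$ is a sum of commutators of components of $B$ with components of $\psi$. The corresponding flat operator is $\mathcal D_0(\beta,\alpha)=(\operatorname{div}\alpha,\operatorname{curl}\alpha-\nabla\beta)$, and $\mathcal D_0^2=-\Delta$.

We use the standard description of $M_k$ [2, 21]. Its tangent space is the $L^2$ kernel of $\mathcal D$, with $\|\psi\|^2=\frac1{2\pi}\int|\psi|^2$. Translations and changes of phase give the parallel vector fields
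$$\psi_{v,q}=(-v\cdot B,\ v\times B+qB),\qquad v\in\mathbf R^3,\ q\in\mathbf R.$$
These satisfy $|\psi_{v,q}|^2=(|v|^2+q^2)e$, and for $k=1$ they span the tangent space. A smooth curve in $M_k$ is represented by fields whose velocity $\psi=(\dot\Phi,\dot A)$ lies in $\ker\mathcal D$. It is a geodesic when $\dot\psi$ is $L^2$-orthogonal to $\ker\mathcal D$. Superposing a uniform translation on a geodesic gives another geodesic.

Differentiating $\mathcal D\psi=0$ gives $\mathcal D\dot\psi=(0,N)$, where
$$N_i=-\epsilon_{ijl}[a_j,a_l]-2[\phi,a_i].$$
Since $N$ is bounded and integrable, there is a unique solution of
$$L\xi=N \tag{3}$$
with $\xi\in L^6$ and $D\xi,[\Phi,\xi]\in L^2$. Along a geodesic, $\dot\psi-\mathcal D^*(0,\xi)$ both lies in $\ker\mathcal D$ and is orthogonal to it. So the geodesic equation is
$$\dot\phi=D\cdot\xi,\qquad \dot a=D\times\xi-[\Phi,\xi]. \tag{4}$$

## 3 Conservation laws

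We write $\langle B\cdot a\rangle=\langle B_i,a_i\rangle$ and $\langle B\times a\rangle_i=\epsilon_{ijl}\langle B_j,a_l\rangle$. The densities of momentum, of electric charge and of twice the kinetic energy are
$$p=\langle B\times a\rangle-\langle\phi,B\rangle,\qquad \rho=\langle B\cdot a\rangle,\qquad \kappa=|\psi|^2,$$
so that $\langle\psi,\psi_{v,q}\rangle=v\cdot p+q\rho$. Introduce also the components along the Higgs field,
$$b=\langle\Phi,B\rangle,\quad \beta=\langle\Phi,\phi\rangle,\quad \alpha=\langle\Phi,a\rangle,\quad z=\langle\Phi,\xi\rangle.$$

Taking the inner product of $\mathcal D\psi=0$ with $\Phi$ gives
$$\mathcal D_0(\beta,\alpha)=(\rho,p). \tag{5}$$
With (1) this yields $\dot e=\Delta\beta=-\operatorname{div}p$. Next, (4) gives
$$\dot\beta=\operatorname{div}z+\sigma,\qquad \dot\alpha=\operatorname{curl}z+\tau,$$
where $\sigma=|\phi|^2-\langle B\cdot\xi\rangle$ and $\tau=\langle\phi,a\rangle-\langle B\times\xi\rangle$. Hence, by (5),
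$$\dot\rho=\operatorname{div}\tau,\qquad \dot p=-\Delta z+\operatorname{curl}\tau-\nabla\sigma. \tag{6}$$

To find $\Delta z$, write
$$\langle\Phi,N\rangle=-\langle[\Phi,a]\times a\rangle-\langle[\Phi,\phi],a\rangle+\langle\phi,[\Phi,a]\rangle$$
and substitute $[\Phi,a]=D\phi-D\times a$ and $[\Phi,\phi]=-D\cdot a$. The result is a divergence. Since $-\Delta z=\langle\Phi,N\rangle-2\partial_j\langle B_j,\xi\rangle$ by (3), we obtain
$$-\Delta z=\partial_j\langle a_j,a\rangle+\tfrac12\nabla(|\phi|^2-|a|^2)-\operatorname{curl}\langle\phi,a\rangle-2\partial_j\langle B_j,\xi\rangle. \tag{7}$$
Inserting this in (6) expresses $\dot p$ as a divergence. Finally, (4) and $\mathcal D\psi=0$ do the same for $\dot\kappa$. Collecting terms, we have:

**Proposition 1.** *Along any geodesic in $M_k$,*
$$\dot e=-\operatorname{div}p,\qquad \dot p_i=-\partial_jS_{ij},\qquad \dot\rho=\operatorname{div}\tau,\qquad \dot\kappa=2\operatorname{div}\big(\langle\phi,\xi\rangle+\langle\xi\times a\rangle\big),$$
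*where*
$$S_{ij}=\tfrac12\kappa\,\delta_{ij}-\langle a_i,a_j\rangle+\langle B_i,\xi_j\rangle+\langle B_j,\xi_i\rangle-\delta_{ij}\langle B\cdot\xi\rangle. \tag{8}$$
*Moreover $\operatorname{tr}S=\sigma+\frac12\kappa$.*

## 4 Locating the particles

We need decay estimates which hold uniformly over $M_k$. The division of a monopole into lumps goes back to Taubes [21], and the exponential estimate below adapts an argument of Jaffe and Taubes [15]. The essential point for us is that $\xi$ decays one power faster than (3) suggests, because of (7). In this section $C$ and $c$ denote positive constants depending only on $k$.

An *$R$-cluster* of a finite set in $\mathbf R^3$ is a maximal subset whose points are joined by chains with steps of length at most $R$. Its *cut-off* is a smooth function $\chi$ with values in $[0,1]$, equal to $1$ within distance $R/4$ of the cluster and to $0$ beyond distance $R/2$, with $|\nabla^l\chi|\le CR^{-l}$ for $l=1,2$.

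**Proposition 2.** *To each $k$-monopole one can assign points $x_1,\dots,x_k$, not necessarily distinct, with the following properties. Put $d(x)=1+\min_i|x-x_i|$. Then*
$$\Big|1-|\Phi|^2-\sum_i|x-x_i|^{-1}\Big|\le Cd^{-2}\qquad\text{where } d\ge2, \tag{9}$$
*and for every unit tangent vector $\psi$, with $\xi$ defined by (3),*
$$|B|+|\psi|+|\xi|\le Cd^{-2},\qquad |[\Phi,B]|+|[\Phi,\psi]|+|[\Phi,\xi]|\le Ce^{-cd}. \tag{10}$$
*Every zero of $\Phi$ is within distance $C$ of some $x_i$, and conversely.*

*Proof:* The curvature is bounded in $L^2$ and $|\Phi|\le1$. By Uhlenbeck's theorem [23] and elliptic regularity, $A$ and $\Phi$ have uniformly bounded derivatives of each order in Coulomb gauges on balls of a fixed size. So if $\eta$ satisfies either $L\eta=f$ or $(L+\mathcal B)\eta=f$, then
$$|\eta(x)|+|D\eta(x)|\le C\big(\|\eta\|_{L^2}+\sup|f|\big), \tag{11}$$
with the norms taken over the unit ball about $x$. By (2) this applies, with $f=0$, to $\psi$ and to $(0,B)$.

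Call a point *bad* if $|\Phi|<\frac12$ or $|B|+|DB|>\delta$ there, where $\delta$ is a small absolute constant. The ball of radius $4k$ about a bad point contains energy at least $c$. In the second case this follows from (11). In the first it follows from (1), because $e$ is bounded and the exterior of the ball contributes at most $\frac14$ to $1-|\Phi|^2$. A maximal $1$-separated set $Z$ of bad points therefore has at most $C$ elements. For the moment define $d$ using $Z$, so that there are no bad points where $d\ge2$.

*The transverse components.* For $\eta$ as in (11), the commutator $u=[\Phi,\eta]$ satisfies
$$Lu=[\Phi,L\eta]-2[B_j,D_j\eta].$$
Where $|\Phi|\ge\frac12$ we have $|[X,Y]|\le C(|X|\,|[\Phi,Y]|+|[\Phi,X]|\,|Y|)$ for all $X,Y$. Also $[\Phi,D\eta]=Du-[B,\eta]$. So where $d\ge2$, with absolute constants,
$$|Lu|\le C\delta(|u|+|Du|)+C|[\Phi,B]|(|\eta|+|D\eta|)+C|f|.$$
Now $\frac12\Delta|u|^2=|Du|^2+4|\Phi|^2|u|^2-\langle u,Lu\rangle$. For small $\delta$ it follows that
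$$\Delta|u|^2\ge|u|^2-C|[\Phi,B]|^2(|\eta|+|D\eta|)^2-C|f|^2. \tag{12}$$
For $\eta=(0,B)$ the right side is at least $\frac12|u|^2$. Comparison with a multiple of $\sum_{y\in Z}e^{-c|x-y|}$ gives $|[\Phi,B]|\le Ce^{-cd}$. The same comparison, with $c$ reduced, then applies to $\eta=\psi$. Hence $|N|\le Ce^{-cd}$, and Kato's inequality gives $|\xi|\le G|N|\le C/d$. Applying (11) and (12) to $\eta=\xi$ completes the second estimate in (10).

*The longitudinal components.* Put $\hat\Phi=\Phi/|\Phi|$, and let $\chi_0$ be a function with bounded gradient which is $0$ for $d\le2$ and $1$ for $d\ge3$. Where $d\ge 2$ we have $|D\hat\Phi|\le C|[\Phi,B]|$, so
$$|\mathcal D_0(\chi_0\langle\hat\Phi,\psi\rangle)|\le Ce^{-cd}.$$
The inverse $\mathcal D_0G$ of $\mathcal D_0$ has a kernel of size $|x|^{-2}$. The convolution $|x|^{-2}*d^{-s}$ is at most $Cd^{-2}$ when $s>3$, and at most $Cd^{-3/2}$ when $s=3$. Hence $|\psi|\le Cd^{-2}$, and in particular $|B|\le Cd^{-2}$.

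Since $z$ vanishes at infinity, (7) now gives
$$|z|\le C|x|^{-2}*(d^{-4}+d^{-2}|\xi|),\qquad\text{while}\qquad |\xi|\le C|z|+Ce^{-cd}.$$
Starting from $|\xi|\le C/d$, we obtain first $|\xi|\le Cd^{-3/2}$ and then $|\xi|\le Cd^{-2}$.

*The positions.* Where $\Phi\neq0$, the curvature of an eigenline bundle of $\Phi$ is a divergence-free field $b_0$ whose fluxes lie in $2\pi\mathbf Z$. It satisfies
$$b_0=\langle\hat\Phi,B\rangle+O(|D\hat\Phi|^2)=\nabla|\Phi|+O(|D\hat\Phi|^2). \tag{13}$$
Thus $\Delta|\Phi|$ is the sum of $\operatorname{div}(\chi_0b_0)$ and the divergence of a field of size $Ce^{-cd}$. The first term is bounded and supported in $\{d\le3\}$. Its integral over the $\nu$th component of this set is $2\pi n_\nu$, with $n_\nu\in\mathbf Z$. Choose $y_\nu\in Z$ in that component and apply $G$. This gives
$$1-|\Phi|=\sum_\nu\frac{n_\nu}{2|x-y_\nu|}+O(d^{-2})\qquad (d\ge2),$$
which implies (9) with the points $y_\nu$ counted $n_\nu$ times.

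Let $\chi$ be the cut-off of an $R$-cluster of $Z$. By (1),
$$\int\chi e=-\tfrac12\int(1-|\Phi|^2)\Delta\chi=2\pi\sum_\nu n_\nu\chi(y_\nu)+O(1/R).$$
The left side is at least $c$ once $R\ge16k$. So if $R$ is a large constant, the total multiplicity of each cluster is positive. These totals add up to $k$. Replace each cluster by one of its points, repeated with this multiplicity, and call the resulting points $x_i$. This changes $d$ by a bounded factor and the sum in (9) by $O(d^{-2})$. Finally, the zeros of $\Phi$ are bad points, and there is a zero near each cluster because the flux of $b_0$ around it is non-zero. ∎

All the densities and fluxes in Proposition 1, and also $\sigma$, are therefore bounded by $Cd^{-4}$. Moreover (1) and (9) give
$$\Big|\frac1{2\pi}\int ge-\sum_ig(x_i)\Big|\le C\int|\Delta g|\,d^{-2} \tag{14}$$
for any smooth compactly supported $g$ which is harmonic where $d\le2$.

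## 5 Asymptotic velocities

Consider a geodesic of unit speed, and choose points $x_i(t)$ as in Proposition 2 at each time.

Suppose $|t-s|\le1$, and let $\chi$ be the cut-off of an $R$-cluster of the $2k$ points $x_i(t),x_i(s)$. Since $\int|p|\le C$, the values of $\int\chi e$ at the two times differ by $O(1/R)$. If $R$ is a large constant, (14) shows that the cluster contains equally many points from each time. We may therefore label the points, first at integer times and then in between, so that for all $s$ and $t$
$$|x_i(t)-x_i(s)|\le C_1(1+|t-s|). \tag{15}$$
Here $C_1\ge1$ depends only on $k$.

Next let $h\ge1$ and $R=16C_1h$. Suppose that at time $t$ the points with labels in a set $I$ are at distance more than $R$ from all the others. We claim that
$$\Big|\sum_{i\in I}\big(x_i(t+h)-2x_i(t)+x_i(t-h)\big)\Big|\le C_2, \tag{16}$$
with $C_2>0$ depending only on $k$. It suffices to treat a single $R$-cluster, with cut-off $\chi$. Put $g(x)=\chi(x)(x-x_{i_0}(t))$ for some $i_0\in I$. During $[t-h,t+h]$ each point stays within $R/8$ of its position at time $t$. So $d\ge R/8$ on the support of $\nabla^2g$, which has volume $O(R^3)$, and $|\nabla^2g|\le C/R$ there. By (14) and Proposition 1,
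$$\frac1{2\pi}\int g\,e(s)=\sum_{i\in I}\big(x_i(s)-x_{i_0}(t)\big)+O(1),\qquad \frac{d^2}{ds^2}\int ge=\int S_{jl}\,\partial_j\partial_lg=O(R^{-2}).$$
This proves (16).

Fix a unit vector $\omega$, and arrange the numbers $\omega\cdot x_i(t)$ in order as $\lambda_1(t)\ge\dots\ge\lambda_k(t)$. Put $\Lambda_m=\lambda_1+\dots+\lambda_m$ and $\Lambda_0=0$. Whatever collisions occur, these sums are nearly convex in time.

**Proposition 3.** *Let $T\ge1$, and let $\ell_m$ be the affine function agreeing with $\Lambda_m$ at $0$ and $T$. Then $\Lambda_m\le\ell_m+CT^{2/3}$ on $[0,T]$, where $C$ depends only on $k$.*

*Proof:* Let $n=\lfloor T^{1/3}\rfloor$, $h=T/n$ and $R=16C_1h$. Choose integers $0\le j\le n$ and $0\le m\le k$ which maximize
$$F(j,m)=\Lambda_m(jh)-\ell_m(jh)+Rm^2-C_2\,j(n-j).$$
The sequence $\ell_m(jh)$ is concave in $m$. So if $0<m<k$, maximality in $m$ forces $\lambda_m-\lambda_{m+1}\ge2R$ at time $jh$. Hence (16) applies to the set $I$ of the $m$ leading points at that time. It also applies if $m=0$ or $m=k$.

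Now $\Lambda_m(t)\ge\sum_{i\in I}\omega\cdot x_i(t)$ for all $t$, with equality at $t=jh$. If $0<j<n$, the second difference of $F$ in $j$ is therefore at least $-C_2+2C_2>0$, which is impossible at a maximum. So $j=0$ or $j=n$, and $F\le Rk^2$ everywhere. This gives the estimate at multiples of $h$, and (15) gives it in between. ∎

The function $f(t)=(\Lambda_m(t)-\Lambda_m(0))/t$ is bounded for $t\ge1$. Proposition 3 gives $f(t)\le f(T)+Ct^{-1/3}$ for $t\le T\le2t$, and hence, by repeated doubling, for all $T\ge t$. So $f$ has a limit $V_m$, and
$$\Lambda_m(t)\le V_mt+O(t^{2/3}). \tag{17}$$
From now on the constants may depend on the geodesic.

A finite set with multiplicities is determined by its projections onto all lines. The unordered set $\{x_i(t)/t\}$ therefore converges, and by (15) so does each $x_i(t)/t$. Let $v_1,\dots,v_n$ be the distinct limits, and let $I_j$ be the set of the $k_j$ labels with limit $v_j$.

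Fix a small $\epsilon>0$ and a smooth function $\chi\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\chi_j=\chi\Big(\frac{|x-v_jt|}{\epsilon t}\Big),\qquad [f]_j=\frac1{2\pi}\int\chi_jf.$$
For large $t$ we have $d\ge ct$ wherever $\chi_j$ is not locally constant. So if $\dot f+\operatorname{div}\mathcal F=0$ is any of our conservation laws,
$$\frac d{dt}[f]_j=\frac1{2\pi}\int(f\dot\chi_j+\mathcal F\cdot\nabla\chi_j)=O(t^{-2}), \tag{18}$$
$$\frac d{dt}[(x-v_jt)f]_j=[\mathcal F-v_jf]_j+\frac1{2\pi}\int(x-v_jt)(f\dot\chi_j+\mathcal F\cdot\nabla\chi_j), \tag{19}$$
and the last integral is $O(1/t)$. By (18), each of $[e]_j,[p]_j,[\rho]_j,[\kappa]_j$ converges with error $O(1/t)$. By (14), the first limit is $k_j$ and
$$[(x-v_jt)e]_j=\sum_{i\in I_j}(x_i-v_jt)+O(1). \tag{20}$$
This is $o(t)$. So (19) shows that $[p]_j\to k_jv_j$, and then that (20) is $O(\log t)$. We write the other two limits as $k_jq_j$ and $2E_j$, and define $u_j\ge0$ by
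$$k_ju_j^2=\lim_{t\to\infty}\big[|\psi-\psi_{v_j,q_j}|^2\big]_j=2E_j-k_j(|v_j|^2+q_j^2). \tag{21}$$
Thus $\frac12k_ju_j^2$ is the internal energy of the cluster. Both $q_j$ and $u_j$ are unchanged when a uniform translation is superposed.

If $k_j=1$ then $u_j=0$. Indeed, by Proposition 2 and the local bounds in its proof, the fields centred at that particle converge along a sequence of times, up to gauge, to a unit monopole and a tangent vector to it. That vector is some $\psi_{v,q}$. Dominated convergence, using (10), gives $(v,q)=(v_j,q_j)$ and $u_j=0$.

Finally, choose $\omega$ so that the numbers $\omega\cdot v_j$ are distinct, and let $m$ be the number of points in the clusters ahead of the $j$th. Since (20) is $O(\log t)$, we have $\Lambda_m=V_mt+O(\log t)$. Subtracting this from (17) for $m+1$ gives $\omega\cdot(x_i-v_jt)\le O(t^{2/3})$ for all $i\in I_j$. Using $\pm\omega$ for three independent directions $\omega$, we conclude that
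$$x_i(t)=v_jt+O(t^{2/3})\qquad(i\in I_j). \tag{22}$$

## 6 Forces between clusters

To follow the centre of a cluster we must evaluate the integrals in (18) and (19). By (1), (5) and (6), the fields between the clusters are given by
$$b=-\nabla Ge,\qquad (\beta,\alpha)=\mathcal D_0G(\rho,p),\qquad z=-\operatorname{div}GS-\operatorname{curl}G\tau+\nabla G\sigma.$$
Let $x=ty$, with $y$ in a compact set avoiding the $v_j$. For any $f$ with $|f|\le Cd^{-4}$,
$$\nabla Gf(ty)=t^{-2}\sum_j[f]_j\,g_j(y)+O(t^{-7/3}),\qquad g_j(y)=\frac{v_j-y}{2|v_j-y|^3}. \tag{23}$$
To see this, expand the kernel about $v_jt$ on a ball whose radius is a small multiple of $t$. The first moment of $|f|$ on this ball is $O(t^{2/3})$, by (22). The region outside these balls contributes $O(t^{-3})$.

Let $\mu$ stand for any function of time which is $O(t^{2/3})$. Equation (19) for $f=p$ and $f=\rho$, together with $\sigma=\operatorname{tr}S-\frac12\kappa$, gives
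$$[S]_j=k_jv_j\otimes v_j+\dot\mu,\qquad [\tau]_j=-k_jq_jv_j+\dot\mu,\qquad [\sigma]_j=k_j|v_j|^2-E_j+\dot\mu.$$
So, with errors $O(t^{-1/3})$,
$$\begin{aligned}
t^2b&=-\sum_jk_jg_j,\qquad t^2\beta=\sum_jk_jv_j\cdot g_j,\qquad t^2\alpha=\sum_jk_j(g_j\times v_j-q_jg_j),\\
t^2z&=\sum_j\Big(-k_j(v_j\cdot g_j)v_j+k_jq_j\,g_j\times v_j+(k_j|v_j|^2-E_j)g_j\Big)+\cdots.
\end{aligned} \tag{24}$$
The dots denote finitely many terms of the form $\dot\mu(t)$ times a smooth function of $y$. By (9) and (10), we may calculate $e$, $p$ and $S$ in this region by replacing $B,\phi,a,\xi$ with $b,\beta,\alpha,z$, making an error $O(t^{-5})$.

Consider the first cluster, and superpose a uniform translation so that $v_1=0$. Since $S$ is linear in $\xi$, equation (18) becomes
$$\frac d{dt}[p]_1=t^{-2}(F_\epsilon+\dot\mu)+O(t^{-7/3}),$$
where the constant vector $F_\epsilon$ comes from the displayed terms of (24). Integration by parts gives $[p]_1=-F_\epsilon/t+O(t^{-4/3})$. For $f=e$, the last term of (19) does not involve $\xi$, and so has the form $F'_\epsilon/t+O(t^{-4/3})$. Therefore
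$$[xe]_1=(F'_\epsilon-F_\epsilon)\log t+\text{const}+O(t^{-1/3}). \tag{25}$$

By (20) the coefficient of $\log t$ is independent of $\epsilon$, so we may evaluate it as $\epsilon\to0$. The integrals are over the shell $\epsilon\le|y|\le2\epsilon$. With $\hat y=y/|y|$, the terms $j=1$ in (24) are
$$\beta=0,\qquad (b,\alpha,z)=(k_1,\ k_1q_1,\ E_1)\,\frac{\hat y}{2|y|^2}.$$
The other terms are smooth at $y=0$. Because $g_j(0)$ is parallel to $v_j$, their values there are
$$(b',\alpha',z')=-\sum_{j>1}(k_j,\ k_jq_j,\ E_j)\,g_j(0).$$
The terms quadratic in the first cluster's own field contribute nothing, since they give $p=0$ and even functions $e$ and $S$. All remaining contributions are $O(\epsilon)$, except that of the cross terms in $\int S\,\nabla\chi_1$. For these, (8) gives at leading order
$$S\hat y=\frac{k_1z'+E_1b'-k_1q_1\alpha'}{2|y|^2}.$$
Hence $F'_\epsilon\to0$ and
$$F_\epsilon\to\sum_{j>1}(k_1E_j+k_jE_1-k_1k_jq_1q_j)\,\frac{v_j}{2|v_j|^3}.$$
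By (21), the bracket equals $\frac12k_1k_j\big(|v_j|^2+(q_1-q_j)^2+u_1^2+u_j^2\big)$.

It remains to remove the dependence on the cut-off. The positive measure $\Delta|\Phi|$ equals $|\Phi||D\hat\Phi|^2$ away from the zeros of $\Phi$, so it is exponentially small between the clusters. By (13), its mass in the ball $|x-v_jt|<\epsilon t$ is $2\pi k_j+O(e^{-ct})$. We define the *centre* of the cluster to be
$$X_j(t)=\frac1{2\pi k_j}\int_{|x-v_jt|<\epsilon t}x\,\Delta|\Phi|.$$
Since $e-\Delta|\Phi|=\frac12\Delta(1-|\Phi|)^2$, we have
$$[xe]_1-k_1X_1=\frac1{4\pi}\int(1-|\Phi|)^2\,\Delta(x\chi_1)+O(e^{-ct}).$$
By (9) and (22) this is a constant plus $O(t^{-1/3})$. Returning to the original frame, we have proved:

**Theorem 1.** *For every $k$ and every geodesic in $M_k$ there are a partition $k=k_1+\dots+k_n$, distinct vectors $v_j$, vectors $X_j^0$, and numbers $q_j$ and $u_j\ge0$, with $u_j=0$ if $k_j=1$, such that the following hold as $t\to+\infty$, for any small $\epsilon>0$.*

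*(i) The zeros of the Higgs field lie within distance $O(t^{2/3})$ of the points $v_jt$.*

*(ii) The integrals of $e,p,\rho,\kappa$ over the ball $|x-v_jt|<\epsilon t$, divided by $2\pi$, are*
$$k_j,\qquad k_jv_j,\qquad k_jq_j,\qquad k_j(|v_j|^2+q_j^2+u_j^2),$$
*with errors $O(1/t)$. Their integrals outside these balls are $O(1/t)$.*

*(iii) The centres satisfy $X_i(t)=v_it+\gamma_i\log t+X_i^0+O(t^{-1/3})$, where*
$$\gamma_i=\frac14\sum_{j\ne i}k_j\Big(|v_i-v_j|^2+(q_i-q_j)^2+u_i^2+u_j^2\Big)\frac{v_i-v_j}{|v_i-v_j|^3}.$$

Reversing time gives the corresponding statement as $t\to-\infty$. For two unit charges, (iii) agrees with the drift calculated from the asymptotic metric in [8].

## 7 Two monopoles and the Kepler problem

The relative motion of two monopoles is geodesic motion on the Atiyah–Hitchin manifold $M_2^0$. Up to a constant factor its metric is
$$w_1w_2w_3\Big(\frac{dr^2}{4r^4}+\sum_{i=1}^3\frac{\sigma_i^2}{w_i^2}\Big),\qquad w_i=-2r^2\frac d{dr}\log(r\vartheta^2).$$
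Here the $\sigma_i$ are the standard invariant forms on $SO(3)$. For $i=1,2,3$, the function $\vartheta$ is the theta constant $\vartheta_4,\vartheta_3,\vartheta_2$ respectively, with nome $e^{-r}$. This is the formula of [2, 8], with the ratio $\pi\mathbf K/\mathbf K'$ of complete elliptic integrals as radial coordinate. For large $r$ this coordinate is asymptotically proportional to the separation. The theta series give, for $\operatorname{Re}r\ge1$,
$$w_{1,2}=-2r\mp8r^2e^{-r}+O(|r^2e^{-2r}|),\qquad w_3=r^2-2r+O(|r^2e^{-2r}|).$$

Let $P$ and $M_i$ be the momenta corresponding to $dr$ and $\sigma_i$. The Hamiltonian $H$ is given by
$$2H=\Big(4r^4P^2+\sum_iw_i^2M_i^2\Big)\Big/w_1w_2w_3,$$
and the angular momentum $J=|M|$ is conserved. Put $M_3=q$, the relative electric charge, and $M_1+iM_2=\sqrt{J^2-q^2}\,e^{\pm i\theta/2}$, with the sign chosen so that $\theta/2$ is conjugate to $q$. The $M_i$ are defined up to changing two of their signs. So for fixed $J$, the variables $r$, $P$, $\theta \bmod 2\pi$ and $q\in(0,J)$ are coordinates on the phase space modulo rotations.

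Fix the speed by $2H=\frac14$, and let $J$ be large. After a change of time, by a factor bounded above and below for large $r$, the motion is
$$\dot r=\partial_PK,\quad \dot P=-\partial_rK,\quad \dot\theta=2\partial_qK,\quad \dot q=-2\partial_\theta K\qquad\text{on } K=0.$$
Here $K=(2H-\frac14)\,w_1w_2w_3/4r^4=K_0+K_1$, with
$$K_0=P^2+\frac{J^2}{r^2}-\frac{2q^2-1}{2r}+\frac{q^2-1}4,\qquad K_1=8(J^2-q^2)\frac{e^{-r}}r\cos\theta+O(J^2|e^{-2r}|).$$
The remainder is holomorphic in $r$, independent of $P$, and affine in each of $q^2$ and $\cos\theta$. The term $K_0$ describes a Kepler problem, whose orbits are ellipses, parabolas or hyperbolas according as $q>1$, $q=1$ or $q<1$.

Assume $|q-1|\le J^{-5}$, and introduce the true anomaly $\varphi\in[-\pi,\pi]$ by
$$\frac Jr-\frac{2q^2-1}{4J}=\varrho\cos\varphi,\qquad P=\varrho\sin\varphi.$$
Then $K_0=\varrho^2-\varrho_0^2$, where
$$\varrho_0^2=\frac{(2q^2-1)^2}{16J^2}+\frac{1-q^2}4,\qquad \varrho_0\sim\frac1{4J}.$$
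Let $r_0(\varphi,q)$ be the value of $r$ when $\varrho=\varrho_0$. Where $1/r_0>0$, the function $r_0$ is at least $J^2$ and increases with $|\varphi|$.

Write $O^*(\delta)$ for a quantity bounded by $\delta$ times a fixed power of $J+|r_0|$, together with its first two derivatives in $\theta$ and $q$. The equation $K=0$ reads $\varrho^2=\varrho_0^2-K_1$. By the contraction principle it has a solution with $\varrho-\varrho_0$ and $r-r_0$ both $O^*(e^{-r_0})$. In the coordinates $(\varphi,\theta,q)$ the motion is then
$$\dot\varphi=\frac{2J}{r_0^2}+O^*(e^{-r_0}),\qquad \dot\theta=q\Big(1-\frac4{r_0}\Big)+O^*(e^{-r_0}),\qquad \dot q=16(J^2-q^2)\frac{e^{-r_0}}{r_0}\sin\theta+O^*(e^{-2r_0}).$$
Remove the Keplerian rotation of $\theta$ by setting
$$\zeta=\theta-\Theta(\varphi,q),\qquad \Theta=\frac q{2J}\int_0^\varphi(r_0^2-4r_0)\,d\varphi.$$
The function $\Theta$ and its $q$-derivatives are bounded by powers of $r_0$. With $\varphi$ as independent variable we obtain
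$$\frac{d\zeta}{d\varphi}=O^*(e^{-r_0}),\qquad \frac{dq}{d\varphi}=\frac8J(J^2-q^2)\,r_0e^{-r_0}\sin(\zeta+\Theta)+O^*(e^{-2r_0}). \tag{26}$$

Extend the right sides by zero where $1/r_0\le0$. They remain continuous, and $C^2$ in $(\zeta,q)$. Integrating from $\varphi=-\pi$ to $\varphi=\pi$ therefore gives a $C^2$ map
$$(\zeta^-,q^-)\mapsto(\zeta^+,q^+),$$
defined for $|q^--1|\le\frac12J^{-5}$ and within $e^{-J^2/2}$ of the identity. The part of a solution on which $1/r_0>0$ is an interval about $\varphi=0$, and describes one encounter of the monopoles. There are three possible outcomes.

- If $q^+>1$, the monopoles reach a greatest separation at $\varphi=\pi$ and begin another encounter.
- If $q^+<1$, they escape, and $P^2$ has a positive limit. We call this *hyperbolic* motion.
- If $q^+=1$, they escape with $q-1$ exponentially small in $r$. Then $P^2\sim1/2r$, so $r$ grows like $t^{2/3}$. We call this *parabolic* motion.

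The value of $q^-$ governs the past in the same way. For $q>1$, the Kepler integrals give the advance of $\theta$ over one ellipse as
$$\Pi(q)=2\Theta(\pi,q)=\frac{2\pi q(3-2q^2)}{(q^2-1)^{3/2}}. \tag{27}$$

## 8 Exchange of electric charge

In the Kepler problem $q^+=q^-$. We now show that, for the true metric, the outcome of a parabolic approach depends on the phase.

**Proposition 4.** *For all sufficiently large $J$ there is a $\zeta_0$ such that $q^+(\zeta_0,1)=1$ and $\partial_\zeta q^+(\zeta_0,1)\neq0$.*

*Proof:* The system (26) is invariant under $(\varphi,\zeta,q)\mapsto(-\varphi,-\zeta,q)$. So a solution with $\zeta=0$ at $\varphi=0$ has $q^+=q^-$. By the intermediate value theorem, one such solution has $q^\pm=1$. Its initial phase $\zeta_0$ tends to $0$ as $J\to\infty$. It therefore suffices to show that, uniformly for real $\zeta$,
$$\partial_\zeta q^+(\zeta,1)=\mathcal A\,(\cos\zeta+o(1)),\qquad \mathcal A\ne0. \tag{28}$$

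Put $s=\tan(\varphi/2)$. For $q=1$ the functions $r_0$ and $\Theta$ are polynomials,
$$r(s)=2J^2(1+s^2),\qquad \Theta(s)=4J^3(s+\tfrac13s^3)-8Js,\qquad \Theta'=2J(r-4).$$
Let $1+Q(\zeta)$ be the value of $q$ at $s=J$ for the solution starting from $(\zeta,1)$ at $s=-J$. For $|s|\ge J$ we have $1/r_0\le2/(3J^4)$. So the flow of (26) over these outer intervals is within $e^{-J^4}$ of the identity in $C^1$. The flow over $[-J,J]$ has bounded first and second derivatives. Hence
$$\partial_\zeta q^+(\zeta,1)=Q'(\zeta)+O(e^{-J^4}). \tag{29}$$
The first approximation to $Q$ given by (26) is $\mathcal A\sin\zeta$, where
$$\mathcal A=32J(J^2-1)\int_{-J}^Je^{-r(s)+i\Theta(s)}\,ds.$$

*The size of $\mathcal A$.* The exponent has a critical point at $s=is_*$, where $s_*\in(0,1)$ is determined by
$$r_*:=2J^2(1-s_*^2)=2Js_*+4.$$
Thus $s_*\to1$ and $r_*=2J+O(1)$. Write $\Theta(is_*)=iY$, so that $Y\sim\frac83J^3$. For real $x$, the exponent at $s=x+is_*$ is exactly
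$$-r_*-Y-(2J^2+4J^3s_*)x^2+\tfrac43iJ^3x^3.$$
Extend the integral to the real line, with error $O(e^{-2J^4})$, and move the contour to $\operatorname{Im}s=s_*$. Rescaling $x$ by $J^{3/2}$ and using dominated convergence, we find
$$\mathcal A=(16\sqrt\pi+o(1))\,J^{3/2}e^{-r_*-Y}. \tag{30}$$

*The error.* Estimates on the real axis are far too weak to compare with (30), so we continue $Q$ to complex $\zeta$. On the strip $|\operatorname{Im}s|\le s_*$ we have
$$\operatorname{Re}r(s)\ge r_*+2J^2(\operatorname{Re}s)^2.$$
So $\operatorname{Re}\Theta'\ge1$, and $\Theta$ is injective on this strip. It is also proper, and $|\operatorname{Im}\Theta|\ge Y$ on the boundary. Its image therefore contains the strip $|\operatorname{Im}\Theta|<Y$.

Suppose that $|\operatorname{Im}s|\le s_*$, $|s|\le2J$ and $|q-1|\le e^{-J}$. Then $\cos\varphi$, $\sin\varphi$, $d\varphi/ds$ and $r_0$ are bounded by powers of $J$. Also $r_0$ and $\Theta$ differ by $o(1)$ from their values at $q=1$. The derivation of (26) therefore holds for complex values of the variables, and gives holomorphic right sides. In the error terms, $e^{-r_0}$ is replaced by
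$$\delta=\exp\big(-\operatorname{Re}r(s)+|\operatorname{Im}(\zeta+\Theta(s))|\big),$$
provided that $\delta\le e^{-J}$.

Given $\zeta$ with $|\operatorname{Im}\zeta|<Y$, join $s=-J$ to $s=J$ by the following path. Its image under $\Theta$ runs vertically from $-\Theta(J)$ to the line $\operatorname{Im}\Theta=-\operatorname{Im}\zeta$, then along this line, and then vertically to $\Theta(J)$. The path lies in $|s|\le2J$ and has length $O(J^6)$. On the horizontal part $\zeta+\Theta$ is real, so $\delta\le e^{-r_*}$. On the vertical parts $s=\pm J+o(1)$, so $\delta\le e^{-J^4}$.

It follows that the solution starting from $(\zeta,1)$ exists along the whole path, and moves by at most $J^Ne^{-r_*}$. Here and below $N$ denotes a fixed exponent. The value at the endpoint is unchanged by small deformations of the path. This construction therefore continues $Q$ to a holomorphic function of period $2\pi$ on $|\operatorname{Im}\zeta|<Y$. Substituting the bound on the displacement back into (26), and applying Cauchy's theorem to the leading term, gives
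$$|Q(\zeta)-\mathcal A\sin\zeta|\le J^Ne^{-2r_*}\qquad(|\operatorname{Im}\zeta|<Y).$$
The $n$th Fourier coefficient of $Q-\mathcal A\sin\zeta$ is thus at most $J^Ne^{-2r_*-|n|Y}$. So for real $\zeta$,
$$Q'(\zeta)=\mathcal A\cos\zeta+O(J^Ne^{-2r_*-Y}).$$
By (30), both this error and the error in (29) are $o(\mathcal A)$. This proves (28). ∎

## 9 Chaotic motion

Fix $J$ as in Proposition 4. By the inverse function theorem, $(q^-,q^+)$ are coordinates on the set of encounters near the one found there. So on a square $|q^\pm-1|\le\epsilon$, the phases are small $C^1$ functions $\zeta^\pm=Z^\pm(q^-,q^+)$.

Consider a succession of encounters with data $(q_n,q_{n+1})$. Two consecutive encounters join into a single orbit when $q_n>1$ and the values of $\theta$ at the greatest separation agree modulo $2\pi$. This says that
$$\Pi(q_n)=2\pi m_n+Z^-(q_n,q_{n+1})-Z^+(q_{n-1},q_n) \tag{31}$$
for an integer $m_n$. This integer counts the turns made by $\theta$ between the two closest approaches.

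By (27), both $\Pi$ and $-\Pi'$ tend to $+\infty$ as $q$ decreases to $1$. Prescribe integers $m_n\ge m_*$, and apply $\Pi^{-1}$ to (31). If $m_*$ is large, the result is a fixed point equation for a map which preserves the sequences with values in $[1,1+\epsilon]$. This map contracts the supremum distance by a factor $\frac12$. So (31) has a unique solution, and it has all $q_n>1$.

The same argument applies if the sequence $m_n$ terminates at either end or at both. We then prescribe the next value of $q$ arbitrarily in $[1-\epsilon,1]$, and obtain hyperbolic or parabolic motion at that end. By (27), the greatest value of $r$ in the $n$th excursion is asymptotic to $2m_n^{2/3}$ as $m_n\to\infty$. A bounded infinite sequence therefore gives bounded motion. An unbounded one gives *oscillatory* motion, meaning that $\limsup r=\infty$ and $\liminf r<\infty$. We have proved:

**Theorem 2.** *For every sufficiently large angular momentum $J$, at the speed $2H=\frac14$, there is an $m_*$ with the following property. Every finite, one-sided or two-sided sequence of integers $m_n\ge m_*$ occurs as the sequence of numbers of turns of $\theta$ between the successive closest approaches along a geodesic in $M_2^0$. The motion can be chosen to be hyperbolic, parabolic, bounded or oscillatory in the past, and independently to be any of these in the future.*

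Now restrict to two-sided sequences with values in $\{m_*,m_*+1\}$. Assign to each the point of closest approach in the encounter $(q_0,q_1)$. If two sequences agree for $|n|\le N$, the contraction estimate shows that their values of $q_0$ and $q_1$ differ by $O(2^{-N})$. The assignment is therefore continuous. It is injective because the orbit determines the sequence.

Its image is a Cantor set $\mathcal C$ in the surface $\varphi=0$, on which the return map is the full shift on two symbols. The return time is bounded. Hence the reduced flow has a compact invariant set of positive topological entropy. Since $SO(3)$ is compact, the same is true of the geodesic flows of $M_2^0$ and of its double cover.

To pass to higher charge we use a theorem of Bielawski [4], found for $k=3$ also by Houghton and Sutcliffe [14]. For every $k\ge2$, the space of strongly centred $k$-monopoles contains a totally geodesic submanifold which, up to a constant scale, is $M_2^0$ or its double cover. The strongly centred monopoles are in turn totally geodesic in $M_k$ [12]. So all the geodesics above have copies in $M_k$.

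Finally, let $F$ be a real-analytic, rotationally invariant first integral on $T^*M_2^0$. It is constant on $\mathcal C$, because the shift has a dense orbit. Change a single symbol $m_N$, and let $\Delta q_n$ be the resulting change in $q_n$. For $N>1$, the contraction estimate on the indices $n\le0$ gives $|\Delta q_0|\le\frac12|\Delta q_1|$. For $N<0$ the estimate on $n\ge1$ gives $|\Delta q_1|\le\frac12|\Delta q_0|$.

Letting $N\to\pm\infty$, we see that $\mathcal C$ accumulates at each of its points in two independent directions. So a smooth function on the surface which is constant on $\mathcal C$ has zero differential along $\mathcal C$. By induction, all its derivatives vanish there. Being analytic, $F$ is constant on an open subset of the surface, and hence on an open subset of the level set of $H$ and $J$. Rescaling the momenta gives the same conclusion whenever $J^2/H$ is large. The analytic form $dF\wedge dH\wedge d(J^2)$ thus vanishes on a set of positive measure, and so everywhere. This gives:

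**Theorem 3.** *For every $k\ge2$, the geodesic flow of the space of strongly centred $k$-monopoles, and hence that of $M_k$, has a compact invariant set of positive topological entropy. For $k=2$, every real-analytic, rotationally invariant first integral of the relative motion is functionally dependent on $H$ and $J^2$.*

Taken together, the theorems separate $k$-monopole dynamics into a regular part and an irregular part. At distances of order $t$, every motion eventually consists of clusters receding under the explicit force law of Theorem 1. Within a cluster, the parabolic motions of Theorem 2 show that the bound $t^{2/3}$ is attained, and the oscillatory motions show that there need be no further decomposition into bound states.
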